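\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\bL}{\mathbb L}
\newcommand{\RG}{R\Gamma}
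\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cotimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\Gr}{Gr}

\title{Finiteness and Hodge theory for pseudoconcave $p$-adic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a theorem of Andreotti--Grauert type for $p$-adic \'etale cohomology. Let $X$ be a smooth, separated, quasi-compact rigid space over a $p$-adic field. Suppose that some reduction of $X$ can be compactified by a boundary of codimension at least $c$. We show that every $\Fp$-local system on $X$ has finite geometric cohomology in degrees up to $c-2$, and that the primitive comparison theorem holds in these degrees. Over a discretely valued field we deduce, in the same range, the de Rham comparison, the Hodge--Tate decomposition and the degeneration of the Hodge-to-de Rham spectral sequence. For the degeneration this range is optimal. The reduction may have arbitrary singularities, and $X$ is not assumed to be algebraic or to embed in a proper space. We also prove a Hartogs theorem for mod $p$ cohomology and apply it to period domains.
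\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Finiteness without properness}
Let $C$ be a complete algebraically closed extension of $\Qp$. By a \emph{variety} we mean a smooth, separated, quasi-compact rigid space of pure dimension. Answering a question of Tate, Scholze \cite{Sch} showed that proper varieties over $C$ have finite mod $p$ cohomology, and built $p$-adic Hodge theory for them on this fact. Without properness finiteness fails at once: for the closed unit disc, $H^1(-,\Fp)$ is infinite.

In complex geometry there is an intermediate situation. Andreotti and Grauert \cite{AG} proved that a manifold whose boundary is concave in enough directions has finite-dimensional coherent cohomology in low degrees. The problem we address is whether Scholze's theorems extend in the same way. We measure concavity on the reduction.

\begin{defn}\label{def:concave}
Let $c\ge1$ be an integer. A variety $X$ of dimension $n$ is \emph{$c$-concave} if it has a formal model $\fX$ whose reduced special fiber is an open subscheme of a proper scheme $P$ over the residue field, with
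$$\dim (P\setminus \fX_s)\le n-c .$$
\end{defn}

Only the special fiber is compactified here, and nothing is asked of its singularities.

\begin{ex}\label{ex:concave}
\begin{enumerate}
\item Every variety is $1$-concave, by Nagata's theorem. A proper variety is $c$-concave for all $c$.
\item Let $\fX$ be a formal model of $X$ and let $T\subset\fX_s$ be closed. We write $X\setminus{]T[}$ for the generic fiber of $\fX\setminus T$. If $X$ is proper and $T$ has codimension at least $c$, then $X\setminus{]T[}$ is $c$-concave.
\item Let $P$ be a proper integral scheme over the residue field and $U\subset P$ a smooth open subset whose complement has codimension at least $c$. The generic fiber of any formal lift of $U$ is $c$-concave, whether or not the lift extends to $P$.
\item Let $\fY$ be a smooth proper divisor in a smooth separated formal scheme of relative dimension $n\ge 2$, and assume its normal bundle $N$ is ample on $\fY_s$. A closed tube of radius $|a|$ around $\fY$, with $0<|a|<1$, reduces to the total space of $N|_{\fY_s}$. This is a projective cone with the vertex removed, so the tube is $n$-concave.
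\end{enumerate}
\end{ex}

Our first result extends Scholze's finiteness and primitive comparison theorems.

\begin{thm}\label{thm:finite}
Let $X$ be a $c$-concave variety over $C$ and $L$ an $\Fp$-local system on $X$. For $i\le c-2$ the group $H^i(X,L)$ is finite, and the natural map
$$H^i(X,L)\otimes_{\Fp}\cO_C/p\longrightarrow H^i(X,L\otimes\cO_X^+/p)$$
is an almost isomorphism. For $i=c-1$ this map is injective.
\end{thm}

As in complex analysis, finiteness comes with an extension theorem. Here $X$ need not be concave.

\begin{thm}\label{thm:hartogs}
Let $X$ be a variety of dimension $n$ over $C$, let $\fX$ be any formal model, and let $T\subset \fX_s$ be closed of dimension at most $n-c$. For every $\Fp$- or $\Zp$-local system $L$ on $X$, the restriction
$$H^i(X,L)\longrightarrow H^i(X\setminus{]T[},L)$$
is bijective for $i\le c-2$ and injective for $i=c-1$.
\end{thm}

\subsection{Hodge theory in the concave range}
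Now let $K$ be a complete discretely valued extension of $\Qp$ with perfect residue field. Take $C=\widehat{\overline K}$, and let $G_K$ be the absolute Galois group of $K$.

\begin{thm}\label{thm:hodge}
Let $X$ be a $c$-concave variety over $K$. Let $\bL$ be a de Rham $\Zp$-local system on $X$, with associated filtered connection $\cE$ and filtered de Rham complex $\DR(\cE)$. Let $i\le c-2$.
\begin{enumerate}
\item The $\Zp$-module $H^i(X_C,\bL)$ is finitely generated, and there is a filtered $G_K$-equivariant isomorphism
$$H^i(X_C,\bL)\otimes_{\Zp}B_\dR\simeq H^i_\dR(X,\cE)\otimes_KB_\dR .$$
\item There is a $G_K$-equivariant isomorphism
$$H^i(X_C,\bL)\otimes_{\Zp}C\simeq\bigoplus_a H^i(X,\gr^a\DR(\cE))\otimes_KC(-a).$$
\item The Hodge-to-de Rham spectral sequence of $\cE$ satisfies $E_1=E_\infty$ in total degree $i$. In particular
$$\dim_K H^i_\dR(X)=\sum_{a+b=i}\dim_K H^b(X,\Omega^a_X)<\infty .$$
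\end{enumerate}
\end{thm}

For every $c$, part 3 fails in degree $c-1$ (Section \ref{ssec:example}). In Section \ref{sec:applications} we deduce a theorem of the fixed part on $2$-concave varieties and a finiteness statement for fundamental groups. We also compute the mod $p$ cohomology of the basic Newton stratum of a Grassmannian in low degrees.

\begin{rem}[Earlier work]
Hodge theory in a range of degrees was developed for pseudoconvex K\"ahler manifolds by Ohsawa and Takegoshi \cite{OT}, and for non-complete algebraic varieties by Bauer--Kosarew \cite{BK} and Arapura \cite{Ar}. For finiteness and extension of coherent sheaves across small subsets, see \cite[Exp.~VIII]{SGA2} and, in rigid geometry, \cite{Lu}.

The closest results for $p$-adic \'etale cohomology are those of Kubrak and Prikhodko \cite[\S1.2, \S6]{KP}. They treat constant coefficients on smooth algebraic schemes and stacks over $\cO_K$ whose de Rham cohomology is finitely generated in low degrees. There they prove finiteness and a crystalline comparison in low degrees. They also prove Theorem \ref{thm:hartogs} with coefficients $\Qp$, when $\fX$ comes from a proper Cohen--Macaulay $\cO_K$-scheme that is smooth outside $T$. We do not recover their crystalline comparison or their results on stacks. What is new here is that the reduction and the local system are arbitrary, that no algebraicity is needed, and that the Hartogs theorem holds integrally. The first two points are linked: a cover trivializing a local system usually has bad reduction even when $X$ has good reduction.

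Some restriction on $X$ is unavoidable. Colmez, Nizio\l{} and Shao \cite{CNS} recently showed that the $C_{\rm st}$ conjecture for general non-proper spaces already fails for a family of elliptic curves over a disc.
\end{rem}

We leave two points open.

\begin{question}
In Theorem \ref{thm:finite}, is $H^{c-1}(X,L)$ also finite? This holds for $c=1$, although the coherent cohomology in degree $c-1$ can be infinite-dimensional.
\end{question}

\begin{question}
Does the Hodge-to-de Rham spectral sequence degenerate in degrees $\le c-2$ for a $c$-concave variety over $C$ that is not defined over a discretely valued field?
\end{question}

\subsection{Plan of the proof}
Let $\cF$ be the derived pushforward of $\cO^+_X/p$ to a formal model. One would like to apply Grothendieck's finiteness theorem for open immersions to $\cF$. That theorem needs lower bounds on depth, and on a singular model we have none for the individual cohomology sheaves of $\cF$.

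We use instead Zavyalov's theorems that $\cF$ is almost coherent, almost concentrated in degrees $\le n$, and almost self-dual \cite{Z1,Z2}. This approach to duality goes back to Gabber. Self-duality turns the upper bound on degrees into a lower bound on the depth of the whole complex. Depth estimates of this kind are also central to Bhatt's work \cite{Bh}. In our case the problem becomes one about $\Ext$ groups into the dualizing complex.

The scheme $\fX/p$ has no given compactification with small boundary. However, modulo a sufficiently small power of $p$ it is a constant deformation of $\fX_s$, so it inherits the compactification $P$. In Section \ref{sec:concave} we use this and a d\'evissage to control the $\Ext$ groups. Section \ref{sec:nearby} draws the consequences for $\cO^+_X/p$.

In Section \ref{sec:proof} we pass to $\Fp$-coefficients by Scholze's Frobenius argument, which works one degree at a time. The degree $c-1$, where no finiteness is available, needs a separate argument (Lemma \ref{lem:lattice}). The injectivity obtained there lets us reach $\Zp$- and $B_\dR$-coefficients in Section \ref{sec:hodge} without losing a degree.

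\subsection{Notations and conventions}
\begin{enumerate}
\item Rigid spaces are viewed as adic spaces. Formal models are admissible, and a model of a separated space is separated. Cohomology is pro-\'etale unless the sheaf is coherent or lives on a scheme. Local systems have finite free stalks. We put $\dim\emptyset=-\infty$.
\item We write $\fm\subset\cO_C$ for the maximal ideal and $k=\cO_C/\fm$. For a model $\fX$ over $\cO_C$ we put $\fX_0=\fX\otimes\cO_C/p$ and $\fX_s=\fX\otimes k$. We denote by $\omega_0$ the relative dualizing complex of $\fX_0$ over $\cO_C/p$. For Grothendieck duality over this base see \cite[\S2]{Z2}.
\item We fix $t\in\cO_C^\flat$ with $|t^\sharp|=|p|$, so that $\cO_C^\flat/t=\cO_C/p$. Almost mathematics is taken with respect to the maximal ideal of $\cO_C$ or of $\cO_C^\flat$. The ring $\cO_C/p$ is almost noetherian \cite[\S1.2]{Z1}. Hence almost finitely generated modules over it are stable under subquotients and extensions.
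\item A complex is \emph{almost in $D^{\ge m}$} if its cohomology in degrees $<m$ is almost zero. This property is stable under extensions and countable homotopy limits.
\end{enumerate}

\section{$c$-concave varieties}\label{sec:concave}

\subsection{Basic properties}
If $X$ is $c$-concave over $K$, then $X_C$ is $c$-concave, by base change of $\fX$ and $P$. So we work over $C$ until Section \ref{ssec:deRham}.

\begin{lem}\label{lem:models}
Let $f\colon Y\to X$ be a finite morphism of varieties of dimension $n$ over $C$, and let $\fX$ be a model of $X$. Then $Y$ has a model $\fY$ which is finite over $\fX$ and has reduced special fiber. If $\fX$ satisfies the condition of Definition \ref{def:concave}, so does $\fY$.
\end{lem}

\begin{proof}
Let $\Spf A\subset\fX$ be an affine open, and let $B$ be the affinoid algebra of the preimage of its generic fiber. Since $B$ is reduced and $C$ is algebraically closed, the finiteness theorem of Grauert--Remmert \cite[\S6.4]{BGR} shows that $B^\circ$ is finite over $A$ and that $B^\circ/\fm B^\circ$ is reduced. The formal schemes $\Spf B^\circ$ glue to $\fY$.

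As $\fY_s$ is reduced, it is finite over $U=(\fX_s)_{\rm red}$. By Zariski's main theorem it is a dense open subscheme of a scheme $P'$ finite over $P$. Being finite over $U$, it is also closed in $P'\times_PU$, and so it equals $P'\times_PU$. Thus $P'\setminus\fY_s$ maps to $P\setminus U$ with finite fibers, and has dimension at most $n-c$.
\end{proof}

\subsection{Ext groups into the dualizing complex}

\begin{construction}\label{con:constant}
The surjection $\cO_C/p\to k$ has a ring section. Indeed, lift a transcendence basis of $k/\Fp$ to $\cO_C^\flat$. The field it generates lies in $\cO_C^\flat$, and so does its algebraic closure, which maps isomorphically onto $k$.

Let $\fX$ be a separated admissible formal scheme. The $\cO_C/p$-schemes $\fX_0$ and $\fX_s\otimes_k\cO_C/p$ are finitely presented. They become isomorphic over $k=\varinjlim\cO_C/\varpi$, where $\varpi$ runs over the divisors of $p$ in $\fm$. Hence for one such $\varpi$, with $R=\cO_C/\varpi$, there is an isomorphism
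$$\fX_R:=\fX\otimes_{\cO_C} R\simeq\fX_s\otimes_kR$$
lifting the identity of $\fX_s$.

Let $\iota\colon\fX_R\to\fX_0$ be the closed immersion. The $\cO_C/p$-module $R$ has a periodic free resolution with differentials $\varpi$ and $p/\varpi$, which gives $\RHom_{\cO_C/p}(R,\cO_C/p)\simeq R$. By functoriality of the twisted inverse image, $\iota^!\omega_0$ is therefore the relative dualizing complex of $\fX_R/R$. Relative dualizing complexes of flat morphisms commute with base change, so
\begin{equation}\label{eq:omega}
\iota^!\omega_0\simeq\omega^\bullet_{\fX_s/k}\otimes_kR .
\end{equation}
\end{construction}

Finitely presented $\cO_C/p$-algebras are coherent rings. We use Zavyalov's approximation theorem \cite[\S1.2]{Z1}: if $\cH$ is an almost coherent sheaf on $\fX_0$ and $a\in\fm$, there is a finitely presented sheaf $\cN$ and a map $\cN\to\cH$ whose kernel and cokernel are killed by $a$.

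\begin{prop}\label{prop:ext}
Let $\fX$ be a separated admissible formal $\cO_C$-scheme and $\cH$ a quasi-coherent sheaf on $\fX_0$.
\begin{enumerate}
\item If $T\subset\fX_s$ is closed, then $\Ext^j_T(\cH,\omega_0)=0$ for $j<-\dim T$.
\item Assume that $\cH$ is almost coherent and that $\fX_s$ is open in a proper $k$-scheme $P$ with $\dim(P\setminus\fX_s)\le e$. Then $\Ext^j(\cH,\omega_0)$ is almost finitely generated over $\cO_C/p$ for $j\le-e-2$.
\end{enumerate}
\end{prop}

\begin{proof}
We start with a remark on a separated $k$-scheme $S$ of finite type and a closed subset $Z\subset S$. The complex $\omega_{S/k}^\bullet$ is represented by the residual complex, whose term in degree $-a$ is a sum of injective hulls at the points of dimension $a$. So its local cohomology sheaves along $Z$ vanish in degrees $<-\dim Z$. The projection $S_R\to S$ is a homeomorphism, and the same vanishing holds for $\omega^\bullet_{S/k}\otimes_kR$. Therefore, for every $\cO_{S_R}$-module $\mathcal M$,
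\begin{equation}\label{eq:vanishing}
\Ext^j_Z(\mathcal M,\omega^\bullet_{S/k}\otimes_kR)=0\qquad\text{for }j<-\dim Z .
\end{equation}

1. The filtration of $\cH$ by the subsheaves $\varpi^m\cH$ is finite, so we may assume that $\varpi\cH=0$. The claim then follows from duality for $\iota$, \eqref{eq:omega} and \eqref{eq:vanishing}.

2. First let $\cH$ be finitely presented. By coherence, so are the sheaves $\varpi^m\cH/\varpi^{m+1}\cH$, and we may again assume that $\cH$ is a sheaf on $\fX_R$. By Construction \ref{con:constant}, $\fX_R$ is a quasi-compact open subscheme of $P_R$. Extend $\cH$ to a finitely presented sheaf $\overline\cH$ on $P_R$. With $Z=P\setminus\fX_s$ and $\omega=\omega^\bullet_{P/k}\otimes_kR$, duality for $\iota$ and \eqref{eq:omega} give an exact sequence
$$\Ext^j_{P_R}(\overline\cH,\omega)\longrightarrow\Ext^j(\cH,\omega_0)\longrightarrow\Ext^{j+1}_Z(\overline\cH,\omega).$$
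For $j\le -e-2$ the right term vanishes by \eqref{eq:vanishing}. The left term is a cohomology group of a bounded below complex with coherent cohomology sheaves on the proper $R$-scheme $P_R$. It is finitely generated by the proper mapping theorem over universally coherent rings \cite[Theorem I.8.1.3]{FK}.

In general, fix $a\in\fm$ and choose $\cN\to\cH$ as above. The kernel of $\Ext^j(\cH,\omega_0)\to\Ext^j(\cN,\omega_0)$ is killed by $a^2$, and its image is almost finitely generated. So $a^3\Ext^j(\cH,\omega_0)$ lies in a finitely generated submodule. As $a$ was arbitrary, we are done.
\end{proof}

\section{Nearby cycles of $\cO^+/p$}\label{sec:nearby}

For a model $\fX$ of $X$, let $\nu$ be the projection from the pro-\'etale site of $X$ to the Zariski site of $\fX_0$. We need the following two results.

\begin{thm}[Zavyalov]\label{thm:zav}
Let $X$ be a variety of dimension $n$ over $C$, let $\fX$ be a model with reduced special fiber, and put $\cF=R\nu_*(\cO^+_X/p)$.
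\begin{enumerate}
\item The sheaves $\cH^b(\cF)$ are quasi-coherent and almost coherent, and they are almost zero for $b>n$ \textup{\cite[\S1.4]{Z1}}.
\item The cup product and Faltings' trace give an almost isomorphism
$$\cF\simeq R\mathcal Hom(\cF,\omega_0)(-n)[-2n].$$
This is the local duality theorem of \textup{\cite{Z2}}; see step \textup{(6)} of \textup{\S1.2} there.
\end{enumerate}
\end{thm}

Both statements are local on $\fX$, and neither requires properness.

\begin{prop}\label{prop:key}
Let $X$ be a variety of dimension $n$ over $C$ and $L$ an $\Fp$-local system on $X$.
\begin{enumerate}
\item Let $\fX$ be any model and $T\subset\fX_s$ a closed subset of dimension at most $n-c$. Then the fiber of
$$\RG(X,L\otimes\cO^+/p)\longrightarrow\RG(X\setminus{]T[},L\otimes\cO^+/p)$$
is almost in $D^{\ge c}$.
\item If $X$ is $c$-concave, then $H^i(X,L\otimes\cO^+/p)$ is almost finitely generated for $i\le c-2$.
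\end{enumerate}
\end{prop}

\begin{proof}
Choose a torsor $Y\to X$ under a finite group $G$ on which $L$ becomes constant on each component. Treating the components of $X$ separately, which Lemma \ref{lem:models} allows, we may assume that $L$ comes from a finite $\Fp[G]$-module $L_0$. Then
$$\RG(X,L\otimes\cO^+/p)\simeq\RG\bigl(G,L_0\otimes\RG(Y,\cO^+/p)\bigr),$$
and likewise over $X\setminus{]T[}$. The functor $\RG(G,-)$ is left $t$-exact, and each term of the bar complex of a module is a finite sum of copies of it. So it is enough to treat $Y$ with constant coefficients. By Lemma \ref{lem:models} we may therefore assume that $L=\Fp$ and that $\fX_s$ is reduced. The preimage of $T$ under a finite map still has dimension at most $n-c$.

Ignoring Tate twists, Theorem \ref{thm:zav} gives an almost isomorphism
$$\cF\simeq R\mathcal Hom(\tau^{\le n}\cF,\omega_0)[-2n].$$
Hence, up to almost isomorphism, $H^i_T(\fX_0,\cF)$ has a finite filtration whose graded pieces are subquotients of
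$$\Ext_T^{\,i-2n+b}(\cH^b(\cF),\omega_0),\qquad 0\le b\le n .$$
The same holds without supports. In every case the exponent is at most $i-n$.

If $i<c$, then $i-n<-\dim T$, and these groups vanish by Proposition \ref{prop:ext}(1). Since $\RG_T(\fX_0,\cF)$ is the fiber in part 1, that part follows.

For part 2, take $\fX$ as in Definition \ref{def:concave} and put $e=n-c$. If $i\le c-2$, then $i-n\le-e-2$, and Proposition \ref{prop:ext}(2) applies.
\end{proof}

\section{Proof of the finiteness and extension theorems}\label{sec:proof}

\subsection{The tilted complex}

\begin{construction}\label{con:M}
Let $X$ be a variety over $C$ and $L$ an $\Fp$-local system. We recall from \cite[Lemma 5.10 and proof of Theorem 5.1]{Sch} three local properties of the sheaf $\cO^{\flat+}=\varprojlim_\varphi\cO^+_X/p$.
\begin{itemize}
\item It is perfect and $t$-torsion free, and $\cO^{\flat+}/t=\cO_X^+/p$.
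\item The map $\cO^{\flat+}\to R\varprojlim_m\cO^{\flat+}/t^m$ is an almost isomorphism.
\item The map $\varphi-1$ is surjective on $\cO^{\flat+}[1/t]$, with kernel $\Fp$.
\end{itemize}
Put
$$M(X)=R\varprojlim_m\RG(X,L\otimes\cO^{\flat+}/t^m).$$
This is a derived $t$-complete complex with a semilinear automorphism $\varphi$, and its derived reduction is $M(X)/t\simeq\RG(X,L\otimes\cO^+/p)$. Since $X$ is quasi-compact and separated, cohomology commutes with inverting $t$. Thus
\begin{equation}\label{eq:AS}
\RG(X,L)\simeq\fib\bigl(M(X)[1/t]\xrightarrow{\ \varphi-1\ }M(X)[1/t]\bigr).
\end{equation}
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:hartogs}]
First let $L$ be an $\Fp$-local system, and let $\Phi$ be the fiber of $M(X)\to M(X\setminus{]T[})$. By Proposition \ref{prop:key}(1), $\Phi/t$ is almost in $D^{\ge c}$. The same then holds for each $\Phi/t^m$ and for their limit $\Phi$. So $\Phi[1/t]\in D^{\ge c}$. By \eqref{eq:AS}, the fiber of $\RG(X,L)\to\RG(X\setminus{]T[},L)$ lies in $D^{\ge c}$, which is the assertion. The case of $\Zp$-local systems follows by d\'evissage and passage to the limit.
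\end{proof}

\subsection{Finiteness and the primitive comparison}
We use the following lemma of Scholze.

\begin{lem}[{\cite[Lemma 2.12]{Sch}}]\label{lem:scholze}
For $m\ge1$ let $M_m$ be an $\cO_C^\flat/t^m$-module, with $M_1$ almost finitely generated. Suppose we are given maps $p_m\colon M_{m+1}\to M_m$ and $q_m\colon M_m\to M_{m+1}$ such that $p_mq_m=t$ and such that
$$M_1\xrightarrow{\ q_m\cdots q_1\ }M_{m+1}\xrightarrow{\ p_m\ }M_m$$
is exact. Suppose also that we are given isomorphisms $\varphi^*M_m\simeq M_{pm}$ compatible with these maps. Then for some $r\ge0$ there are almost isomorphisms $M_m\simeq(\cO_C^\flat/t^m)^r$ under which $p_m$ is the projection, $q_m$ is multiplication by $t$, and $\varphi$ is the coordinatewise Frobenius.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Write $M=M(X)$ and let $i\le c-2$. The modules $M_m=H^i(M/t^m)$ satisfy the hypotheses of Lemma \ref{lem:scholze}. The maps and the exactness come from the long exact sequences, the Frobenius isomorphisms come from the perfectness of $\cO^{\flat+}$, and $M_1$ is almost finitely generated by Proposition \ref{prop:key}(2). The same applies in degree $i-1$, so the $\varprojlim^1$ term in Milnor's sequence for $H^i(M)$ is almost zero. We conclude that for $i\le c-2$:
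\begin{enumerate}
\item[(a)] $H^i(M)$ is almost isomorphic to $(\cO_C^\flat)^{r_i}$, with the coordinatewise Frobenius;
\item[(b)] $H^i(M)/t\to H^i(M/t)$ is an almost isomorphism.
\end{enumerate}
As $C^\flat$ is algebraically closed, $\varphi-1$ is surjective on $H^i(M)[1/t]$ for $i\le c-2$. So \eqref{eq:AS} gives
\begin{equation}\label{eq:fixed}
H^i(X,L)=\bigl(H^i(M)[1/t]\bigr)^{\varphi=1}\qquad\text{for }i\le c-1 .
\end{equation}
For $i\le c-2$ this group is $\Fp^{r_i}$, sitting in the standard way in the module of (a). Together with (b), this proves the theorem in these degrees.

It remains to treat $H=H^{c-1}(M)$. By (b) for $i=c-2$, the module $H[t]$ is almost zero. Then all $t$-power torsion of $H$ is almost zero, so it equals $H[t]$. The quotient $N=H/H[t]$ is therefore $t$-torsion free. It is derived $t$-complete, being the image of multiplication by $t$ on the derived complete module $H$.

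By \eqref{eq:fixed}, the natural map embeds $V=H^{c-1}(X,L)$ in $N^{\varphi=1}$. Lemma \ref{lem:lattice} shows that $V\otimes\cO_C^\flat/t\to N/t$ is injective. This map factors through $H/t$, which embeds in $H^{c-1}(M/t)$. So $V\otimes\cO_C^\flat/t\to H^{c-1}(M/t)$ is injective as well.
\end{proof}

\section{$p$-adic Hodge theory for $c$-concave varieties}\label{sec:hodge}

\subsection{Integral coefficients}

\begin{prop}\label{prop:Zp}
Let $X$ be a $c$-concave variety over $C$ and $\bL$ a $\Zp$-local system on $X$. For $i\le c-2$ the module $H^i(X,\bL)$ is finitely generated, and
$$H^i(X,\bL)\otimes_{\Zp}C\xrightarrow{\ \sim\ }H^i(X,\bL\otimes\widehat\cO_X).$$
\end{prop}

\begin{proof}
The complex $A=\RG(X,\bL)$ is derived $p$-complete, and hence so are its cohomology modules. For $i\le c-2$ the group $H^i(A)/p\subset H^i(X,\bL/p)$ is finite by Theorem \ref{thm:finite}. So $H^i(A)$ is finitely generated, by the derived Nakayama lemma.

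The group $H^{c-1}(A)[p]$ is a quotient of $H^{c-2}(X,\bL/p)$, so it is finite too. The torsion subgroup of $H^{c-1}(A)$ is then the sum of a finite group and finitely many copies of $\Qp/\Zp$. A derived complete module has zero Tate module, so no such copies occur.

Thus $H^{c-1}(A)\otimes\cO_C$ has bounded $p$-power torsion, and the derived $p$-completion of $\tau^{\ge c-1}A\otimes\cO_C$ stays in $D^{\ge c-1}$. Since $\tau^{\le c-2}A$ is perfect, we get
$$H^i(A\cotimes\cO_C)=H^i(A)\otimes\cO_C\qquad\text{for }i\le c-2 .$$

Let $Q$ be the cone of $A\cotimes\cO_C\to R\varprojlim_m\RG(X,\bL\otimes\cO^+/p^m)$. By Theorem \ref{thm:finite}, including the injectivity in degree $c-1$, the complex $Q/p$ is almost in $D^{\ge c-1}$. As $Q$ is derived complete, $Q$ is almost in $D^{\ge c-1}$. Inverting $p$ gives the claim.
\end{proof}

\subsection{The de Rham comparison and degeneration}\label{ssec:deRham}
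Let $X$, $\bL$ and $\cE$ be as in Theorem \ref{thm:hodge}.

\begin{construction}\label{con:theta}
Put $A=\RG(X_C,\bL)$, and consider the filtered complexes
$$D=\RG(X,\DR(\cE)),\qquad\Theta=\RG(X_C,\bL\otimes\mathbb B_\dR).$$
The filtration on $D$ is finite. Using a finite affinoid cover, we represent each $\gr^aD$ by a bounded complex of $K$-Banach spaces. The filtration on $\Theta$ is complete and exhaustive, with $\gr^j\Theta=\RG(X_C,\bL\otimes\widehat\cO)(j)$; see \cite[Theorem 6.5]{Sch}.

Since $\bL$ is de Rham, the Poincar\'e lemma \cite[Corollary 6.13]{Sch} gives a filtered resolution of $\bL\otimes\mathbb B_\dR$ by the de Rham complex of $\cE\otimes\cO\mathbb B_\dR$. We get $G_K$-equivariant filtered maps
$$A\otimes_{\Zp}B_\dR\xrightarrow{\ \alpha\ }\Theta\xleftarrow{\ \beta\ }D\otimes_KB_\dR .$$
For affinoids $U\subset X$ with a toric chart, $\RG(U_C,\gr^j\cO\mathbb B_\dR)=\cO(U)\cotimes_KC(j)$ by \cite[Proposition 6.16]{Sch}. Apply this to each term of the resolution, as in the proof of \cite[Theorem 7.11]{Sch}. It identifies $\gr^j\beta$ with the natural map
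\begin{equation}\label{eq:graded}
\bigoplus_a\gr^aD\otimes_KC(j-a)\longrightarrow\bigoplus_a\gr^aD\cotimes_KC(j-a)\simeq\gr^j\Theta .
\end{equation}
Nothing here uses properness or concavity.
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Throughout, $i\le c-2$. By Proposition \ref{prop:Zp}, $H^i(A)$ is finitely generated and $H^i(\gr^j\alpha)$ is bijective. In particular $H^i(\gr^j\Theta)$ is finite-dimensional.

By \eqref{eq:graded} and Lemma \ref{lem:banach}, $\gr^j\beta$ is injective on cohomology in all degrees. It follows that $H^i(\gr^aD)$ is finite-dimensional. The same lemma then shows that $H^i(\gr^j\beta)$ is bijective. Taking $j=0$ proves part 2.

To pass from graded pieces to $B_\dR$, we replace the sources of $\alpha$ and $\beta$ by complete ones. For $\alpha$ we take $\tau^{\le c-2}A\otimes B_\dR$, which is complete because $\tau^{\le c-2}A$ is perfect.

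For $\beta$, recall that a finitely filtered complex of vector spaces is filtered quasi-isomorphic to one whose associated graded has zero differential. Represent $D$ in this way. Then $D^0,\dots,D^{c-2}$ are finite-dimensional, and so is the subcomplex
$$D'=\bigl(D^0\to\dots\to D^{c-2}\to d(D^{c-2})\bigr),$$
which we give the induced filtration. The map $\gr D'\to\gr D$ is bijective on cohomology in degrees $\le c-2$ and injective in degree $c-1$. The filtered complex $D'\otimes B_\dR$ is complete.

Lemma \ref{lem:filtered} now applies to both maps, with $m=c-2$. It gives isomorphisms
$$H^i(A)\otimes_{\Zp}B_\dR\xrightarrow{\ \sim\ }H^i(\Theta)\xleftarrow{\ \sim\ }H^i(D)\otimes_KB_\dR ,$$
and identifies $\Fil^j$ on each side with the image of $H^i(\Fil^j\Theta)$. These isomorphisms are $H^i(\alpha)$ and $H^i(\beta)$, so they are equivariant. This proves part 1.

Finally, parts 1 and 2 give
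$$\dim_KH^i(D)=\operatorname{rank}_{\Zp}H^i(A)=\sum_a\dim_KH^i(\gr^aD)<\infty .$$
The left side is the total dimension of $E_\infty$ in degree $i$, and the right side is that of $E_1$. Part 3 follows.
\end{proof}

\subsection{Example: the complement of a ball in $\mathbb P^c$}\label{ssec:example}
Let $z_1,\dots,z_c$ be affine coordinates on $\mathbb P^c_K$, and let $X$ be the complement of the tube of the origin. It is $c$-concave, and it is covered by the $c$ affinoids
$$U_j=\{\,|z_j|\ge\max(1,|z_1|,\dots,|z_c|)\,\}.$$
Functions on $U_1\cap\dots\cap U_c$ are convergent series in the monomials $z^u$ with $\sum u_j\le0$. On the intersection that omits $U_j$, only monomials with $u_j\ge0$ occur. So the monomials with all $u_j<0$ give linearly independent \v Cech classes, and $H^{c-1}(X,\cO_X)$ is infinite-dimensional.

Let $\xi\neq0$ be the class of $(z_1\cdots z_c)^{-1}$. Contracting $d\xi\in H^{c-1}(X,\Omega^1_X)$ with the global vector field $\sum z_j\partial/\partial z_j$ gives $-c\,\xi$. Hence $d\xi\ne0$, and the Hodge-to-de Rham spectral sequence has a nonzero differential leaving total degree $c-1$.

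\section{Applications}\label{sec:applications}

\subsection{Forms, flat sections and fundamental groups}

\begin{cor}
Let $X$ be a geometrically connected $c$-concave variety over $K$.
\begin{enumerate}
\item Every global $a$-form on $X$ with $a\le c-2$ is closed, and it is exact only if it is zero.
\item \textup{(Fixed part.)} Let $c\ge2$, and let $\bL$ be a de Rham $\Zp$-local system. Then the rank of $H^0(X_C,\bL)$ equals the dimension of the space of global flat sections of $\cE$. In particular, if $\cE$ is trivial as a connection, then $\bL$ is constant on $X_C$.
\item The maximal pro-$p$ quotient of every open subgroup of the profinite group $\pi_1(X_C)$ is finitely generated if $c\ge3$, and finitely presented if $c\ge4$.
\end{enumerate}
\end{cor}

\begin{proof}
Part 1 says that $E_1^{a,0}=E_\infty^{a,0}$. Part 2 is Theorem \ref{thm:hodge}(1) for $i=0$.

For part 3, let $Y\to X_C$ be the corresponding cover and $\Pi$ the pro-$p$ group in question. By Lemma \ref{lem:models}, $Y$ is $c$-concave. The maximal pro-$p$ cover of $Y$ has no nontrivial $\Fp$-torsors. So the Hochschild--Serre spectral sequence gives $H^1(\Pi,\Fp)=H^1(Y,\Fp)$ and $H^2(\Pi,\Fp)\subset H^2(Y,\Fp)$. Now apply Theorem \ref{thm:finite}.
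\end{proof}

\subsection{Small closed subsets and period domains}
Because Theorem \ref{thm:hartogs} allows every formal model, it has a form that mentions none.

\begin{cor}\label{cor:closed}
Let $X$ be a variety of dimension $n$ over $C$. Let $Z$ be a closed subset of the underlying topological space, of Krull dimension at most $n-c$. For every $\Fp$- or $\Zp$-local system $L$ on $X$, the map $H^i(X,L)\to H^i(X\setminus Z,L)$ is bijective for $i\le c-2$ and injective for $i=c-1$.
\end{cor}

\begin{proof}
The space $X$ is the inverse limit of the special fibers of its models, and each specialization map $\spc_\fX$ is closed \cite[\S II.3.1]{FK}. So $T_\fX=\spc_\fX(Z)$ is closed, and every chain of specializations in $T_\fX$ lifts to $Z$. Hence $\dim T_\fX\le n-c$.

Since $Z$ is closed, it is the intersection of the sets $\spc_\fX^{-1}(T_\fX)$. Thus $X\setminus Z$ is the filtered union of the open subspaces $X\setminus{]T_\fX[}$. By Theorem \ref{thm:hartogs}, the fiber of $\RG(X,L)\to\RG(X\setminus Z,L)$ is a homotopy limit of complexes in $D^{\ge c}$, so it lies in $D^{\ge c}$.
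\end{proof}

Let $\Gr$ be the Grassmannian of $m$-planes in $C^h$. A point of $\Gr$ defines a degree $m$ modification of the trivial rank $h$ bundle on the Fargues--Fontaine curve. The slopes $\lambda_1\ge\dots\ge\lambda_h$ of this modification divide $\Gr$ into finitely many strata, each stable under specialization and generization. Caraiani and Scholze \cite[\S3.5 and Proposition 4.2.23]{CS} show that the semistable stratum $\Gr^{\rm ss}$ is open, and that the stratum of $\lambda$ has dimension
$$m(h-m)-\sum_{i<j}(\lambda_i-\lambda_j).$$
The space $\Gr^{\rm ss}$ is an admissible period domain. For the larger weakly admissible domains, compactly supported mod $p$ cohomology was computed in \cite{CDHN}.

\begin{cor}
For $i\le\gcd(h,m)-2$, restriction gives an isomorphism $H^i(\Gr,\Fp)\simeq H^i(\Gr^{\rm ss},\Fp)$. The same holds with coefficients $\Zp$.
\end{cor}

\begin{proof}
Suppose $\lambda$ is not constant, and let the subbundle of largest slope have rank $r$ and degree $e$. Then
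$$\sum_{i<j}(\lambda_i-\lambda_j)\ge\sum_{i\le r<j}(\lambda_i-\lambda_j)=he-rm,$$
which is a positive multiple of $\gcd(h,m)$. A chain of specializations stays inside one stratum. So Corollary \ref{cor:closed} applies to $Z=\Gr\setminus\Gr^{\rm ss}$ with $c=\gcd(h,m)$.
\end{proof}

\appendix
\section{Three lemmas on complete modules}

\begin{lem}\label{lem:lattice}
Let $N$ be a $t$-torsion free, derived $t$-complete $\cO_C^\flat$-module with a Frobenius-semilinear endomorphism $\varphi$. For every $\Fp$-subspace $V\subset N^{\varphi=1}$, the map $V\otimes\cO_C^\flat/t\to N/t$ is injective.
\end{lem}

\begin{proof}
We may assume that $V$ has a finite basis $v_1,\dots,v_r$. These vectors are independent over $C^\flat$ in $N[1/t]$. Otherwise take a shortest relation with one coefficient equal to $1$. Subtracting its image under $\varphi$ shows that all its coefficients lie in $\Fp$, which is absurd.

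Put $\Lambda=N\cap(V\otimes C^\flat)$. A torsion free derived complete module is $t$-adically separated. Hence $\|x\|=\inf\{|a|: a\in C^\flat,\ x\in a\Lambda\}$ is a norm on $V\otimes C^\flat$. All norms on a finite-dimensional space over a complete field are equivalent, so the coordinates of the elements of $\Lambda$ are bounded.

If $\sum a_jv_j\in\Lambda$, then $\sum a_j^{p^m}v_j\in\Lambda$ for all $m\ge0$. This forces $|a_j|\le1$. Thus $\Lambda=V\otimes\cO_C^\flat$. Since $\Lambda\cap tN=t\Lambda$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:banach}
Let $E$ be a complex of $K$-Banach spaces. The map $H^i(E)\otimes_KC\to H^i(E\cotimes_KC)$ is injective. It is bijective if $H^i(E)$ is finite-dimensional.
\end{lem}

\begin{proof}
Suppose $\sum x_j\otimes a_j$ is a boundary, where the $x_j$ are cycles and the $a_j\in C$ are independent over $K$. As $K$ is discretely valued, there are continuous functionals $C\to K$ dual to the $a_j$. Applying them shows that each $x_j$ is a boundary.

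As a $K$-Banach space, $C$ is isomorphic to a space $c_0(I,K)$ of null families. So $E\cotimes_KC=c_0(I,E)$, and its cycles in degree $i$ form $c_0(I,Z^i)$, where $Z^i\subset E^i$ is the space of cycles. If $H^i(E)$ is finite-dimensional, lift it to a subspace $W\subset Z^i$. The surjection $E^{i-1}\oplus W\to Z^i$ is open by Banach's theorem, so it remains surjective after applying $c_0(I,-)$.
\end{proof}

\begin{lem}\label{lem:filtered}
Let $f$ be a map of complexes with complete and exhaustive descending filtrations. Suppose that every $\gr^jf$ is bijective on cohomology in degrees $\le m$ and injective in degree $m+1$. Then $f$ and every $\Fil^jf$ are bijective on cohomology in degrees $\le m$.
\end{lem}

\begin{proof}
The cones of the maps $\gr^jf$ lie in $D^{\ge m+1}$. This subcategory is closed under extensions, homotopy limits and filtered colimits.
\end{proof}

\end{document}
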